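\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}

\title{Loop pruning and exchangeable events\\ of transient Markov chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the events of a transient Markov chain that are unaffected when finitely many steps are reordered. Diaconis and Freedman conjectured in 1980 that, for reorderings which preserve the transition counts, every such event is determined by the total transition counts. This was known for chains with infinitely many cutpoints and for walks on trees. We prove the conjecture for every transient chain, and in fact for every transient Markov exchangeable sequence, and we find the conditional law of the trajectory given its counts. We then show that the corresponding statement for occupation numbers, which goes back to a question of Kaimanovich, is false in general. Both proofs separate the trajectory into a retained path and a collection of pruned loops.
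\end{abstract}

\section{Introduction}

How much can be said about a trajectory if one knows where it has been and which steps it has taken, but not in which order? For a random sequence $(X_n)_{n\ge0}$ in a countable set $I$, let
\[
\xi_n(x):=\sum_{k=0}^{n}\one\{X_k=x\},
\qquad
M_n(x,y):=\sum_{k=0}^{n-1}\one\{X_k=x,\ X_{k+1}=y\}
\]
be its occupation numbers and its transition counts up to time $n$. The \emph{exchangeable} and the \emph{partially exchangeable} $\sigma$-fields are
\[
\cE:=\bigcap_{n\ge0}\sigma(\xi_n,X_{n+1},X_{n+2},\ldots),
\qquad
\cG:=\bigcap_{n\ge0}\sigma(M_n,X_n,X_{n+1},\ldots).
\]
For i.i.d.\ sequences $\cE$ is trivial by the Hewitt--Savage law. The situation changes when $X$ is \emph{transient}, that is, when almost surely every state is visited finitely often. Then the limits $\xi:=\lim_n\xi_n$ and $M:=\lim_nM_n$ are finite, and they are measurable with respect to $\cE$ and $\cG$, respectively. The problem is whether they carry all the information in these $\sigma$-fields.

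For $\cG$, the problem comes from the work of Diaconis and Freedman~\cite{DF} on de Finetti's theorem. Call two finite sequences \emph{equivalent} if they have the same first state and the same transition counts, and call $X$ \emph{Markov exchangeable} if equivalent sequences are equally likely to be its initial segment. Every Markov chain has this property. Diaconis and Freedman proved that a recurrent Markov exchangeable sequence is a mixture of Markov chains. In the transient case they conjectured that $\cG$ is generated by $M$, up to null sets; see also \cite[Conjecture~1.1]{JLP}. For $\cE$, Kaimanovich~\cite{Kai} asked when it is generated by $\xi$, motivated by random walks on lamplighter groups. The conjecture is the case of this question in which the chain is replaced by its chain of transitions $(X_n,X_{n+1})$.

The general results so far rest on cutpoints. James and Peres~\cite{JP} obtained positive answers for chains with infinitely many cutpoints, including transient walks with bounded steps on $\ZZ^d$. James, Lyons and Peres~\cite{JLP} constructed a transient birth-and-death chain with only finitely many cutpoints, and treated nearest-neighbor walks on trees by a separate argument. The strongest result we know is that of Halberstam and Hutchcroft~\cite{HH}. They prove that there are infinitely many cut times, and hence that the conjecture holds, under a condition on the decay of the Green function along the trajectory. Polynomial decay suffices, and their condition is sharp for the existence of cut times in birth-and-death chains. A proof for all chains therefore has to do without cutpoints.

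In this paper we give such a proof. We also show that the two problems have different answers: transition counts always suffice, while occupation numbers do not.

\subsection{Main results}

Our first result proves the conjecture of Diaconis and Freedman.

\begin{theorem}\label{thm:DF}
Let $X$ be a transient Markov chain or, more generally, a transient Markov exchangeable sequence. Then $\cG=\sigma(M)$ up to null sets.
\end{theorem}

It follows from an explicit description of the trajectory given its counts. Write $\NN=\{0,1,\ldots\}$. For a matrix $m:I\times I\to\NN$ with finite row sums $d_m(x):=\sum_ym(x,y)$, the \emph{$m$-chain} is the Markov chain with transition probabilities $m(x,y)/d_m(x)$ on the states with $d_m(x)>0$. Let $h_m(y,x)$ be the probability that the $m$-chain started at $y$ ever visits $x$, with $h_m(x,x)=1$. We call $m$ \emph{admissible} if some transient Markov exchangeable sequence has $M=m$ almost surely.

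\begin{theorem}\label{thm:law}
For every admissible $m$ there is exactly one Markov exchangeable law $\PP_m$ under which $M=m$ almost surely. Under $\PP_m$, the state $X_0$ is the only one whose row sum in $m$ exceeds its column sum. Given $X_0,\ldots,X_n$, put $x=X_n$ and $m'=m-M_n$. If $d_{m'}(x)=1$, the next step is the only remaining transition out of $x$. Otherwise,
\begin{equation}\label{eq:rule}
\PP_m(X_{n+1}=y\mid X_0,\ldots,X_n)=\frac{m'(x,y)\,h_{m'}(y,x)}{d_{m'}(x)-1}.
\end{equation}
\end{theorem}

Part (i) of the next corollary is the transient counterpart of the representation theorem in~\cite{DF}.

\begin{corollary}\label{cor:main}
Let $X$ be a transient Markov exchangeable sequence.
\begin{enumerate}
\item[(i)] Almost surely $M$ is admissible and the conditional law of $X$ given $M$ is $\PP_M$. The laws $\PP_m$ are exactly the transient extreme points of the set of Markov exchangeable laws.
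\item[(ii)] Almost surely, for every visited state $x$, the expected number of visits to $x$ by the $M$-chain started at $X_0$ equals $\xi(x)$.
\end{enumerate}
\end{corollary}

Our last result gives what is, to our knowledge, the first chain for which the answer to Kaimanovich's question is negative.

\begin{theorem}\label{thm:counter}
There is an irreducible transient Markov chain, in which every state has finitely many possible successors and predecessors, with an event in $\cE$ that differs from every event in $\sigma(\xi)$ by a set of positive probability.
\end{theorem}

\subsection{Loop pruning and proof strategy}

Our decompositions resemble the loop-pruning decomposition of Li and Zheng~\cite{LZ}. To study the maximum local time of simple random walk, they split the path into a retained part and a family of pruned loops. The loops play the role of the holding times of a continuous-time walk: given the retained part, they have a product structure. Their argument reinserts the loops one at a time and controls the conditional probability that a further loop is attached at the current position \cite[Section~3.3]{LZ}. We borrow their terminology, although we use none of their theorems.

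For Theorem~\ref{thm:law}, we prune all loops based at the current position, and we ask for the probability that a given edge lies in a pruned loop. Exchanging a piece of a loop with a piece of the retained path shows that this probability depends only on the endpoint of the edge. It is therefore a harmonic function of the $m$-chain. Since the pruned loops are finite, this function vanishes at infinity, and the maximum principle identifies it. This determines the law of the next step. Such exchanges are classical for Eulerian trails and also appear in~\cite{DF}. For a finite trajectory, the analogue of \eqref{eq:rule} can be read off from the BEST theorem~\cite{BEST}, which underlies Zaman's urn models~\cite{Zaman}. What has to be shown for an infinite trajectory is that no information enters from infinity.

For Theorem~\ref{thm:counter}, we decorate a birth-and-death chain of the kind used in~\cite{JLP} with loops that act as holding times. The occupation numbers reveal how many loops lie between two neighboring sites, but not at which of the two sites they are based. The parity of the number of holds at the origin can then be recovered from $\xi_n$ and $X_n$, essentially by comparing the elapsed time with the position. It cannot be recovered from $\xi$. Indeed, one can change this parity, move or insert or delete one loop at every level, and leave $\xi$ unchanged. At level $k$ there are at least of order $k^{3/4}$ loops, and if the operations are chosen with random signs, their total cost is finite. A parity that survives at infinity is also the mechanism of the classical examples in which intersections and suprema of $\sigma$-fields cannot be interchanged; see~\cite{vW}.

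\begin{remark}\label{rem:scope}
Theorem~\ref{thm:DF} identifies some Poisson boundaries without any moment or entropy assumption. Let $X$ be a transient random walk on a countable group $G$, with step distribution supported on $S$. Then $(M_n,X_n)$ is a random walk on the wreath product $(\bigoplus_S\ZZ)\wr G$, the lamp at $x$ being $(M_n(x,xs))_{s\in S}$. Its tail $\sigma$-field is $\cG$, so its Poisson boundary is given by the final lamp configuration. The results of \cite{LP,FS} allow far more general lamps, but require finite entropy.

Two questions are not settled here. We have no closed-form test for admissibility, although Corollary~\ref{cor:main}(ii) is a necessary condition. Also, the chain in Theorem~\ref{thm:counter} is not reversible, and we do not know whether $\xi$ generates $\cE$ for all reversible transient chains.
\end{remark}

\subsection{Organization}

Section~\ref{sec:decomp} introduces the loop-pruned decomposition of an Eulerian ray and computes the probability that an edge is pruned. Section~\ref{sec:DF} deduces Theorems~\ref{thm:DF} and~\ref{thm:law} and Corollary~\ref{cor:main}. In Section~\ref{sec:counter} we construct the chain of Theorem~\ref{thm:counter} and reduce the theorem to a proposition about loop counts, which is proved in Section~\ref{sec:parity}.

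\section{Loop-pruned decomposition of an Eulerian ray}\label{sec:decomp}

\subsection{Basic definitions}

In this section $\Gamma$ is an infinite directed multigraph with finite degrees and no isolated vertices. Edges from a vertex to itself are allowed. We write $e^+$ for the endpoint of an edge $e$, and $d(x)$ for the out-degree of $x$. A \emph{trail} is a directed path, regarded as a sequence of edges, in which no edge is repeated. Concatenation is denoted by juxtaposition.

\begin{definition}[Eulerian rays and uniform laws]
An \emph{Eulerian ray} from $o$ is an infinite trail that starts at $o$ and uses every edge of $\Gamma$. For a finite trail $\sigma$ from $o$, let $[\sigma]$ be the set of Eulerian rays that begin with $\sigma$. A probability measure $P$ on Eulerian rays from $o$ is \emph{uniform} if $P[\sigma]=P[\tau]$ whenever the trails $\sigma$ and $\tau$ have the same set of edges.
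\end{definition}

Assume from now on that a uniform law $P$ exists. Every $x\ne o$ then has in-degree $d(x)\ge1$, and $o$ has in-degree $d(o)-1$. The \emph{$\Gamma$-walk} is the Markov chain that leaves each vertex along a uniformly chosen outgoing edge. Let $h(x)$ be the probability that it ever visits $o$ when started at $x$, with $h(o)=1$.

An Eulerian ray $\omega$ visits $o$ exactly $d(o)$ times. Cutting it at these visits gives the decomposition
\begin{equation}\label{eq:decomp}
\omega=\lambda_1\lambda_2\cdots\lambda_{d(o)-1}\,\omega'.
\end{equation}
Each \emph{pruned loop} $\lambda_j$ is a finite trail from $o$ to $o$ with no intermediate visit to $o$. The \emph{retained path} $\omega'$ starts at $o$ and never returns. For an edge $e$, set
\[
A_e:=\{e\text{ belongs to a pruned loop}\}.
\]

\subsection{Exchanging pruned and retained pieces}

\begin{lemma}\label{lem:switch}
If $e^+=f^+$, then $P(A_e)=P(A_f)$.
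\end{lemma}

\begin{proof}
Put $x=e^+=f^+$. If $x=o$, both probabilities equal $1$. Assume that $x\ne o$ and $e\ne f$.

The event $A_e\setminus A_f$ is the disjoint union of the sets $[\sigma]$, where $\sigma$ ranges over the set $\Sigma_{e,f}$ of finite trails of the form
\[
\sigma=\lambda_1\cdots\lambda_{j-1}\,(\alpha\,e\,\beta)\,\lambda_{j+1}\cdots\lambda_{d(o)-1}\,(\alpha' f).
\]
Here $j$ is arbitrary, the $\lambda_i$ and $\alpha e\beta$ are loops at $o$ with no intermediate visit to $o$, and $\alpha'f$ starts at $o$ and does not return. Both $\alpha e$ and $\alpha'f$ lead from $o$ to $x$ without returning to $o$. We may therefore exchange them:
\[
\sigma^*:=\lambda_1\cdots\lambda_{j-1}\,(\alpha' f\,\beta)\,\lambda_{j+1}\cdots\lambda_{d(o)-1}\,(\alpha\,e).
\]
Then $\sigma^*\in\Sigma_{f,e}$, and the same operation applied to $\sigma^*$ gives back $\sigma$. So $\sigma\mapsto\sigma^*$ is a bijection from $\Sigma_{e,f}$ to $\Sigma_{f,e}$. It preserves the set of edges, whence $P[\sigma]=P[\sigma^*]$. Summing over $\sigma$ gives $P(A_e\setminus A_f)=P(A_f\setminus A_e)$.
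\end{proof}

\subsection{Distribution of the pruned loops}

The following proposition is the main result of this section.

\begin{proposition}\label{prop:pruned}
For every edge $e$, we have $P(A_e)=h(e^+)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:switch}, there is a function $\varphi$ on the vertices such that $P(A_e)=\varphi(e^+)$ and $\varphi(o)=1$.

\smallskip\noindent\textbf{(1) The function $\varphi$ is harmonic off $o$.}
Let $x\ne o$. Along the ray, each edge entering $x$ is followed by an edge leaving $x$, and this pairs the $d(x)$ incoming edges with the $d(x)$ outgoing ones. Two paired edges lie in the same piece of \eqref{eq:decomp}. Hence the number of pruned edges entering $x$ equals the number of pruned edges leaving $x$. Taking expectations,
\[
d(x)\,\varphi(x)=\sum_{g\text{ leaving }x}\varphi(g^+).
\]

\noindent\textbf{(2) The function $\varphi$ vanishes at infinity.}
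Fix $\varepsilon>0$. Since only finitely many edges are pruned, there is a finite set $F$ of edges that contains all of them with probability at least $1-\varepsilon$. Let $K$ consist of $o$ and the endpoints of the edges in $F$. Every $x\notin K$ is the endpoint of an edge outside $F$, so $\varphi(x)\le\varepsilon$.

\smallskip\noindent\textbf{(3) Identification.}
From every vertex there is a directed path that leaves the finite set $K$, as one sees by following an Eulerian ray. So the $\Gamma$-walk almost surely leaves $K$. Stop it on its first visit to $\{o\}\cup K^c$. By (1), (2) and optional stopping, $\varphi(x)\le h(x)+\varepsilon$. On the other hand, $\varphi$ is nonnegative, harmonic off $o$ and equal to $1$ at $o$, so $\varphi\ge h$. Since $\varepsilon$ is arbitrary, $\varphi=h$.
\end{proof}

\begin{corollary}\label{cor:first}
The $\Gamma$-walk started at $o$ returns to $o$ with probability $1-1/d(o)$. If $d(o)\ge2$, then for every edge $g$ leaving $o$,
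\begin{equation}\label{eq:first}
P(\text{the first edge is }g)=\frac{h(g^+)}{d(o)-1}.
\end{equation}
\end{corollary}

\begin{proof}
Exactly $d(o)-1$ of the edges leaving $o$ are pruned. By Proposition~\ref{prop:pruned}, the sum of $h(g^+)$ over the edges $g$ leaving $o$ is therefore $d(o)-1$, which is the first claim. Since $P$ is uniform, the law of $(\lambda_1,\ldots,\lambda_{d(o)-1})$ is invariant under permutations. The event $A_g$ says that one of these loops begins with $g$. Hence $\lambda_1$ begins with $g$ with probability $P(A_g)/(d(o)-1)$.
\end{proof}

The decomposition can be repeated at later times. For a finite trail $\sigma$ from $o$, let $\Gamma\setminus\sigma$ be obtained from $\Gamma$ by deleting the edges of $\sigma$ and then all isolated vertices.

\begin{lemma}\label{lem:restart}
If $P[\sigma]>0$, then, conditionally on $[\sigma]$, the remainder of the ray has a uniform law on the Eulerian rays of $\Gamma\setminus\sigma$ from the endpoint of $\sigma$.
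\end{lemma}

\begin{proof}
The remainder begins with $\tau$ with conditional probability $P[\sigma\tau]/P[\sigma]$, and this depends only on the set of edges of $\tau$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:DF} and~\ref{thm:law}}\label{sec:DF}

\subsection{Uniqueness given the counts}

\begin{proof}[Proof of Theorem~\ref{thm:law}]
Let $m$ be admissible, and let $X$ be any Markov exchangeable sequence with $M=m$ almost surely. The row sums of $m$ are finite, so $X$ is transient. It leaves its initial state once more often than it enters it, and it enters and leaves every other state equally often. This identifies $o:=X_0$.

Let $\Gamma$ have $m(x,y)$ parallel edges from $x$ to $y$, on the vertex set $\{x:d_m(x)>0\}$. Independently for each $(x,y)$, match the transitions of $X$ from $x$ to $y$ with these edges by a uniform random bijection. This turns $X$ into an Eulerian ray from $o$. Let $P$ be its law. If a trail $\sigma$ from $o$ visits $x_0,\ldots,x_n$ and contains $m_\sigma(x,y)$ edges from $x$ to $y$, then
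\[
P[\sigma]=\PP(X_0=x_0,\ldots,X_n=x_n)\prod_{x,y}\frac{(m(x,y)-m_\sigma(x,y))!}{m(x,y)!}.
\]
By Markov exchangeability, the right-hand side depends only on $m_\sigma$. Thus $P$ is uniform.

Condition on the first $n$ edges being $\sigma$, and put $x=x_n$ and $m'=m-m_\sigma$. The $(\Gamma\setminus\sigma)$-walk is the $m'$-chain. By Lemma~\ref{lem:restart}, we may apply Corollary~\ref{cor:first} to $\Gamma\setminus\sigma$ with starting point $x$. If $d_{m'}(x)\ge2$, summing \eqref{eq:first} over the $m'(x,y)$ remaining edges from $x$ to $y$ gives the right-hand side of \eqref{eq:rule}. If $d_{m'}(x)=1$, the next step is forced. In both cases the answer depends on $\sigma$ only through $x_0,\ldots,x_n$. This proves \eqref{eq:rule}, which determines the law of $X$.
\end{proof}

\subsection{Conditioning on the partially exchangeable $\sigma$-field}

\begin{proof}[Proof of Theorem~\ref{thm:DF}]
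We work on the path space $I^{\NN}$. Let $\mathbf x$ and $\mathbf y$ be equivalent sequences of $n+1$ states. They have the same last state, and they remain equivalent when the same finite sequence is appended to both. Hence
\begin{equation}\label{eq:swap}
\PP\bigl((X_0,\ldots,X_n)=\mathbf x,\ A\bigr)=\PP\bigl((X_0,\ldots,X_n)=\mathbf y,\ A\bigr)
\end{equation}
for every $A\in\sigma(M_n,X_n,X_{n+1},\ldots)$, and in particular for every $A\in\cG$.

Let $\mathcal H$ be either $\cG$ or $\sigma(M)$, so that $\sigma(M)\subset\mathcal H\subset\cG$. Consider a regular conditional law of $X$ given $\mathcal H$. There are only countably many pairs $(\mathbf x,\mathbf y)$, so \eqref{eq:swap} shows that this law is almost surely Markov exchangeable. Since $M$ is $\mathcal H$-measurable, the law is almost surely concentrated on paths with the observed value of $M$. Thus $M$ is almost surely admissible, and Theorem~\ref{thm:law} gives
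\begin{equation}\label{eq:same}
\PP(\,\cdot\mid\cG)=\PP_M=\PP(\,\cdot\mid M)\qquad\text{almost surely}.
\end{equation}
For $A\in\cG$ we conclude that $\one_A=\PP(A\mid M)$ almost surely.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:main}}

\begin{proof}[Proof of (i)]
The first assertion is contained in \eqref{eq:same}. If $\PP_m$ is a nontrivial convex combination of two Markov exchangeable laws, then both are concentrated on $\{M=m\}$, so both equal $\PP_m$. Conversely, let a transient law be extreme. By \eqref{eq:swap}, conditioning it on an event in $\sigma(M)$ preserves Markov exchangeability. Hence $M$ is almost surely constant, and the law is some $\PP_m$.
\end{proof}

\begin{proof}[Proof of (ii)]
By (i), we may fix an admissible $m$, with $\Gamma$ and $P$ as above. Let $G(o,x)$ be the expected number of visits to $x$ by the $\Gamma$-walk from $o$. We must show that $G(o,x)=d(x)$.

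Define the \emph{backward walk} as follows. At $x$ it chooses uniformly among $d(x)$ options. These are to follow one of the incoming edges backwards and, if $x=o$, to be killed. Let $q(x)$ be the probability that it is eventually killed when started at $x$. Both $q(x)$ and $G(o,x)/d(x)$ equal the sum of $\prod_{i=0}^nd(x_i)^{-1}$ over all directed paths $o=x_0,\ldots,x_n=x$ in $\Gamma$. So it suffices to prove $q\equiv1$. Corollary~\ref{cor:first} gives $G(o,o)=d(o)$, that is, $q(o)=1$. By Lemma~\ref{lem:restart}, the same holds in $\Gamma\setminus\sigma$, at the endpoint of $\sigma$, whenever $P[\sigma]>0$.

Fix $x$, choose a trail $\sigma$ from $o$ to $x$ with $P[\sigma]>0$, and let $S$ be its vertex set. Suppose that the backward walk in $\Gamma$ can step from some $y\in S$ to some $z\notin S$ and then avoid $S$ forever with positive probability. Let $\sigma'$ be an initial part of $\sigma$ that ends at $y$. Deleting $\sigma'$ removes neither the edges from $z$ to $y$ nor any edge entering a vertex outside $S$. So the backward walk in $\Gamma\setminus\sigma'$ started at $y$ also survives with positive probability, a contradiction.

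Thus the backward walk started in $S$ keeps returning to $S$ until it is killed. From each point of the finite set $S$ it is killed with positive probability, by following $\sigma$ backwards. Hence $q(x)=1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:counter}}\label{sec:counter}

We first define the chain and the counts of its loops. We then exhibit an exchangeable random variable and reduce the theorem to Proposition~\ref{prop:parity}.

\subsection{The chain}

For $k\in\NN$, set
\begin{equation}\label{eq:weights}
R_k:=\frac1{\log(k+2)},\qquad
w_k:=\frac1{4(R_k-R_{k+1})}\ge\frac{(k+2)\log^2(k+2)}4,
\end{equation}
and let $D_k:=5w_{k-1}+5w_k+\one\{k=0\}$, where $w_{-1}:=0$. The state space consists of the \emph{spine} $\NN$ and of states $a_{k,i},b_{k,i}$ for $k\in\NN$ and $1\le i\le L_k$. The integers $L_k\ge1$ will be chosen in \eqref{eq:Lk}. We call the pair $(a_{k,i},b_{k,i})$ a \emph{lane} of \emph{cell} $k$. The chain $X$ starts at $0$, and its nonzero transition probabilities are $p(0,0)=1/D_0$ and
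\begin{gather*}
p(k,k+1)=\frac{2w_k}{D_k},\qquad p(k+1,k)=\frac{2w_k}{D_{k+1}},\\
p(k,a_{k,i})=\frac{3w_k}{L_kD_k},\qquad p(k+1,b_{k,i})=\frac{3w_k}{L_kD_{k+1}},\\
p(a_{k,i},b_{k,i})=p(a_{k,i},k+1)=p(b_{k,i},a_{k,i})=p(b_{k,i},k)=\frac12 .
\end{gather*}
It is irreducible, and every state has finitely many successors and predecessors.

After entering a lane, the chain alternates between its two states, and makes $j\ge1$ visits to them with probability $2^{-j}$ before coming back to the spine. There are two cases.
\begin{itemize}
\item If $j$ is odd, which has probability $2/3$, the chain arrives at the other end of the cell. The two states of the lane receive different numbers of visits. We call this a \emph{lane crossing}.
\item If $j$ is even, the chain comes back to the site from which it entered. Each state of the lane receives $j/2$ visits, \emph{whichever end it was entered from}. We call this a \emph{lane loop}.
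\end{itemize}

Let $Y$ be the chain $X$ observed on the spine, with each step labeled by its type and its cell. From either end of cell $k$, it makes a direct crossing with weight $2w_k$, a lane crossing with weight $2w_k$, and a lane loop with weight $w_k$. At $0$ it can also \emph{hold}, with weight $1$. The probability of a step from $k$ is its weight divided by $D_k$.

The law of $Y$ does not depend on $(L_k)$. Apart from its loops, $Y$ is the birth-and-death chain with conductance $4w_k$ between $k$ and $k+1$, so that $R_k$ is the resistance from $k$ to infinity. Hence $Y$ and $X$ are transient, and $\xi(k)$ is geometric for every $k$. Let $N_k\le\xi(k)+\xi(k+1)$ be the total number of entries into lanes of cell $k$, and choose
\begin{equation}\label{eq:Lk}
L_k\ge(k+1)^2\,\EE[N_k^2].
\end{equation}
The lanes are chosen uniformly and independently of $Y$. So some lane of cell $k$ is entered twice with probability at most $\EE[N_k^2]/L_k\le(k+1)^{-2}$. By the Borel--Cantelli lemma, almost surely
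\begin{equation}\label{eq:fresh}
\text{in all but finitely many cells, no lane is entered twice.}
\end{equation}

\subsection{Reduction to a proposition on loop counts}

The last step of $Y$ from $k$ is a crossing to $k+1$. These last steps form the retained path, and we write $\epsilon_k$ for the type, direct or lane, of the one from $k$. All other steps belong to pruned loops. We count them as follows:
\begin{itemize}
\item $H$ is the number of holds at $0$;
\item $u_k$ and $u'_k$ are the numbers of direct and of lane crossings from $k$ to $k+1$, the last step from $k$ being excluded;
\item $v_k$ and $v'_k$ are the numbers of direct and of lane crossings from $k+1$ to $k$;
\item $f_k$ and $g_k$ are the numbers of lane loops of cell $k$ based at $k$ and at $k+1$.
\end{itemize}
These satisfy $u_k+u'_k=v_k+v'_k$ and
\begin{equation}\label{eq:xi}
\begin{aligned}
\xi(0)&=1+(u_0+u'_0+f_0)+H,\\
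\xi(k)&=1+(u_k+u'_k+f_k)+(v_{k-1}+v'_{k-1}+g_{k-1}),\qquad k\ge1.
\end{aligned}
\end{equation}
The information about $Y$ that the occupation numbers can reveal is contained in
\[
\cO:=\bigl(\xi(k),\ \epsilon_k,\ u'_k,\ v'_k,\ f_k+g_k\bigr)_{k\in\NN}.
\]

\begin{proposition}\label{prop:parity}
The parity of $H$ is not almost surely equal to a measurable function of $\cO$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:counter} assuming Proposition~\ref{prop:parity}]
Let $\Lambda_n(k)$ be the number of lanes of cell $k$ with $\xi_n(a_{k,i})=\xi_n(b_{k,i})\ge1$, and let $\Lambda(k)$ be its limit. At times $n$ with $X_n\in\NN$, put
\[
Z_n:=\sum_{k\in\NN}\xi_n(k)-1-X_n-\sum_{k\in\NN}\Lambda_n(k)\pmod 2 .
\]
Let $Z$ be the indicator of the event that $Z_n=1$ for infinitely many such $n$. Since $Z_n$ is a function of $(\xi_n,X_n)$, the variable $Z$ is $\cE$-measurable.

At such a time, $Y$ has made $\sum_k\xi_n(k)-1$ steps, and the number of crossings among them has the parity of $X_n$. The other steps are holds and lane loops. In a cell where no lane is entered twice, $\Lambda_n(k)$ is the number of lane loops made so far. By \eqref{eq:fresh} and transience, $Z_n$ is eventually constant, and
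\begin{equation}\label{eq:Z}
Z=H+\sum_{k\in\NN}\bigl(f_k+g_k-\Lambda(k)\bigr)\pmod2,
\end{equation}
where only finitely many terms of the sum are nonzero.

We can construct $X$ from $Y$ and a family $\mathcal M$ of marks that is independent of $Y$. For each cell take three i.i.d.\ sequences of marks: one for upward lane crossings, one for downward lane crossings, and one for lane loops, regardless of their base. A mark consists of a uniform lane index and a length $j$, with the law $2^{-j}$ conditioned on the appropriate parity. Give the $r$-th step of each kind the $r$-th mark of its sequence. A lane loop contributes the same visits to its lane from either base. Therefore the whole family $\xi$, and also the sum in \eqref{eq:Z}, are functions of $(\cO,\mathcal M)$.

Suppose that $Z$ were almost surely a function of $\xi$. By \eqref{eq:Z}, the parity of $H$ would almost surely be a function of $(\cO,\mathcal M)$. Since $\mathcal M$ is independent of $(H,\cO)$, Fubini's theorem would allow us to fix the value of $\mathcal M$. This contradicts Proposition~\ref{prop:parity}. So the event $\{Z=1\}$ has the required property.
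\end{proof}

\section{Proof of Proposition~\ref{prop:parity}}\label{sec:parity}

The proof has three steps. We first condition on an auxiliary field that makes the loop counts of different cells independent. We then define a random modification of the loops that preserves $\cO$ and changes the parity of $H$. Finally, we show that the modified law is absolutely continuous with respect to the original one. Below, $c$ and $C$ denote positive absolute constants.

\subsection{Conditional distribution of the loop counts}

Given $Y$, let $\ell=(\ell_k)_{k\in\NN}$ be independent Gamma variables, where $\ell_k$ has shape $\xi(k)$ and rate $D_k$. Set
\[
t_k:=2w_k\sqrt{\ell_k\ell_{k+1}},\qquad \mu_k:=w_k\min(\ell_k,\ell_{k+1}).
\]
The next lemma is a form of the Ray--Knight theorem~\cite{Knight}. We include the computation in order to keep track of the types of the steps.

\begin{lemma}\label{lem:indep}
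Given $\ell$, the variable $H$ and the variables $\epsilon_k$, $f_k$, $g_k$ and $(u_k,u'_k,v_k,v'_k)$, $k\in\NN$, are all independent, with the following laws.
\begin{enumerate}
\item[(i)] The variables $H$, $f_k$ and $g_k$ are Poisson with means $\ell_0$, $w_k\ell_k$ and $w_k\ell_{k+1}$, and $\epsilon_k$ is uniform.
\item[(ii)] The vector $(u_k,u'_k,v_k,v'_k)$ consists of four independent Poisson variables of mean $t_k$, conditioned on $u_k+u'_k=v_k+v'_k$.
\end{enumerate}
Moreover, $\ell$ has the law of $(|B(R_k)|^2/2)_{k\in\NN}$, where $B$ is a standard planar Brownian motion started at the origin.
\end{lemma}

\begin{proof}
Fix $K\ge1$ and observe $Y$ only on $\{0,\ldots,K\}$. From $K+1$ the chain returns to $K$ with probability $R_{K+1}/R_K$. So the final escape from $K$ has weight $4w_K(1-R_{K+1}/R_K)=1/R_K$. We merge the lane loops of cell $K$ based at $K$ and the excursions above $K$ into one type of loop at $K$. It has weight $s_K:=5w_K-1/R_K$, and we let $z$ be the number of its occurrences.

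A trajectory is determined by the ordered lists of the steps taken from each site. Prescribe $H$, $z$ and the variables of the cells $k<K$, subject to $u_k+u'_k=v_k+v'_k$. Then every ordering of the $\xi(k)-1$ non-final steps from each site $k\le K$ arises from exactly one trajectory. To see this, insert the loops level by level: the list at $k+1$, cut after each downward crossing, supplies one piece for each upward crossing from $k$. The probability of the prescribed values is therefore a constant depending only on $K$, times
\[
\prod_{k\le K}\frac{(\xi(k)-1)!}{D_k^{\xi(k)}}\ \prod_{\text{types of non-final steps}}\frac{(\text{weight})^{\text{count}}}{(\text{count})!}.
\]
Multiply by the Gamma densities $D_k^{\xi(k)}\ell_k^{\xi(k)-1}e^{-D_k\ell_k}/(\xi(k)-1)!$. The joint density of the counts and of $(\ell_0,\ldots,\ell_K)$ is then proportional to
\begin{equation}\label{eq:joint}
\prod_{k\le K}e^{-D_k\ell_k}\cdot\frac{\ell_0^H}{H!}\,\frac{(s_K\ell_K)^z}{z!}
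\prod_{k<K}\frac{t_k^{\,u_k+u'_k+v_k+v'_k}\,\one\{u_k+u'_k=v_k+v'_k\}}{u_k!\,u'_k!\,v_k!\,v'_k!}\,
\frac{(w_k\ell_k)^{f_k}}{f_k!}\,\frac{(w_k\ell_{k+1})^{g_k}}{g_k!}.
\end{equation}
This gives the stated conditional laws given $(\ell_0,\ldots,\ell_K)$, for $H$ and the cells $k<K$. They do not depend on $K$, so letting $K\to\infty$ gives them given $\ell$.

Summing \eqref{eq:joint} over the counts, we find that $(\ell_0,\ldots,\ell_K)$ has density proportional to
\[
e^{-\ell_K/R_K}\prod_{k<K}e^{-4w_k(\ell_k+\ell_{k+1})}\,I_0\bigl(8w_k\sqrt{\ell_k\ell_{k+1}}\bigr),
\qquad I_0(2x):=\sum_{n\ge0}\frac{x^{2n}}{(n!)^2}.
\]
By \eqref{eq:weights}, the vector with entries $\Phi_k:=B(R_k)/\sqrt2$, $k\le K$, has density proportional to
\[
\exp\Bigl\{-|\Phi_K|^2/R_K-\sum_{k<K}4w_k|\Phi_k-\Phi_{k+1}|^2\Bigr\}.
\]
Integrate out the angles, using $I_0(x)=\frac1{2\pi}\int_0^{2\pi}e^{x\cos\theta}\,d\theta$. This shows that $(|\Phi_k|^2)_{k\le K}$ has the same density as $(\ell_k)_{k\le K}$.
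\end{proof}

\begin{lemma}\label{lem:many}
Almost surely, $\sum_k\mu_k^{-2}<\infty$.
\end{lemma}

\begin{proof}
We use Spitzer's test~\cite{Spitzer}: if $\psi:[1,\infty)\to(0,1)$ is decreasing and $\int_1^\infty\frac{dt}{t|\log\psi(t)|}<\infty$, then almost surely $|B(t)|\ge\sqrt t\,\psi(t)$ for all large $t$. Take $\psi(t)=e^{-t/8}$. By time inversion, almost surely $|B(s)|^2\ge s\,e^{-1/(4s)}$ for all small $s>0$. By Lemma~\ref{lem:indep}, for all large $k$,
\[
\ell_k\ge\frac{(k+2)^{-1/4}}{2\log(k+2)}.
\]
Together with \eqref{eq:weights}, this gives $\mu_k\ge ck^{3/4}$ for all large $k$. All the $\mu_k$ are positive, so the lemma follows.
\end{proof}

From now on we fix a value of $\ell$ for which Lemma~\ref{lem:many} holds. We write $\PP^\ell$ for the conditional law of the \emph{configuration}, by which we mean the family of variables in Lemma~\ref{lem:indep}. Norms $\|\cdot\|_p$ and the expectation $\EE^\ell$ refer to this law. By \eqref{eq:xi}, $\cO$ is a function of the configuration.

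We shall need one more property of $\PP^\ell$. If $\mu_k\ge1$, and $\pi$ is the Poisson law of mean $t_k\ge2\mu_k$, then
\begin{equation}\label{eq:dom}
\PP^\ell(u_k=i,\ v_k=j)\le C\,\pi(i)\,\pi(j),\qquad i,j\in\NN.
\end{equation}
Indeed, the ratio of the left-hand side to $\pi(i)\pi(j)$ is a quotient of two probabilities. The numerator is the probability that two independent Poisson variables of mean $t_k$ differ by $j-i$, which is at most $\max\pi\le Ct_k^{-1/2}$. The denominator is the probability that two independent Poisson variables of mean $2t_k$ are equal. This is at least $ct_k^{-1/2}$, by the inequalities of Chebyshev and Cauchy--Schwarz.

\subsection{Moving the loops}

Let $J=(J_k)_{k\in\NN}$ be independent uniform signs, independent of the configuration. We define the \emph{modified configuration} by replacing $H$ with $H-J_0$ and acting on each cell $k$ as follows.
\begin{itemize}
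\item If $J_k\ne J_{k+1}$, add $J_k$ to both $u_k$ and $v_k$. This inserts or deletes a loop $k\to k+1\to k$.
\item If $J_k=J_{k+1}$, add $J_k$ to $f_k$ and subtract it from $g_k$. This moves a lane loop to the other end of the cell.
\end{itemize}
In both cases, the contribution of cell $k$ to $\xi(k)$ in \eqref{eq:xi} changes by $J_k$, and its contribution to $\xi(k+1)$ changes by $-J_{k+1}$. These changes cancel at every site, including $0$. The variables $\epsilon_k,u'_k,v'_k,f_k+g_k$ and the constraint $u_k+u'_k=v_k+v'_k$ are unaffected. Thus
\begin{equation}\label{eq:preserve}
\text{the modification preserves $\cO$ and changes the parity of $H$.}
\end{equation}

Call the modification \emph{legal} if all the resulting counts are nonnegative. This is certainly the case when $H$ and all the $u_k,v_k,f_k,g_k$ are positive. By Lemma~\ref{lem:indep} and \eqref{eq:dom}, cell $k$ fails this condition with probability less than $1$, and at most $Ce^{-\mu_k}$ when $\mu_k\ge1$. These bounds are summable by Lemma~\ref{lem:many}. By independence, the modification is legal with positive probability. Hence
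\[
\mathbb Q^\ell(A):=\operatorname{Prob}(\text{the modification is legal and its result lies in }A)
\]
defines a nonzero finite measure on configurations. Here the probability is taken over both $\PP^\ell$ and $J$.

\begin{proposition}\label{prop:ac}
The measure $\mathbb Q^\ell$ is absolutely continuous with respect to $\PP^\ell$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:parity} assuming Proposition~\ref{prop:ac}]
Suppose that $H=F(\cO)\pmod2$ almost surely, for some measurable $F$. For almost every $\ell$, this identity then holds $\PP^\ell$-almost surely, and hence $\mathbb Q^\ell$-almost everywhere. By \eqref{eq:preserve}, however, it fails $\mathbb Q^\ell$-almost everywhere. This is impossible, because $\mathbb Q^\ell$ is nonzero.
\end{proof}

\subsection{The cost of the modification}

It remains to prove Proposition~\ref{prop:ac}. A fixed operation in cell $k$ has a second-moment cost of order $\mu_k^{-1}$, and these costs need not be summable. Averaging over the signs reduces the cost to order $\mu_k^{-2}$.

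For a Poisson variable $N$ of mean $\mu$, set
\[
\alpha_{+1}(N):=\frac N\mu,\qquad \alpha_{-1}(N):=\frac\mu{N+1}.
\]
For $s=\pm1$, the function $\alpha_s$ is the density, with respect to the law of $N$, of the law of $N+s$ restricted to $\NN$.

\begin{lemma}\label{lem:poisson}
Let $N$ and $N'$ be independent Poisson variables with means at least $\mu\ge1$. Then, for $s,s'\in\{\pm1\}$,
\begin{align*}
\EE\bigl[(\alpha_s(N)\alpha_{s'}(N')-1)^2\bigr]&\le C\mu^{-1},\\
\EE\bigl[(\alpha_s(N)\alpha_{s'}(N')+\alpha_{-s}(N)\alpha_{-s'}(N')-2)^2\bigr]&\le C\mu^{-2}.
\end{align*}
\end{lemma}

\begin{proof}
Let $\nu\ge\mu$ be the mean of $N$. We have $\EE[(N+1-\nu)^8]\le C\nu^4$, and also
\[
\EE[(N+1)^{-8}]\le8!\,\EE\Bigl[\frac1{(N+1)\cdots(N+8)}\Bigr]\le 8!\,\nu^{-8}.
\]
Moreover,
\[
\alpha_{+1}(N)-1=\frac{N-\nu}{\nu},\quad
\alpha_{-1}(N)-1=\frac{\nu-N-1}{N+1},\quad
\alpha_{+1}(N)+\alpha_{-1}(N)-2=\frac{(N+1-\nu)^2}{\nu(N+1)}-\frac1\nu .
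\]
By H\"older's inequality, the first two expressions have $L^2$ norm at most $C\nu^{-1/2}$, and the third has $L^2$ norm at most $C\nu^{-1}$. The same bounds hold for $N'$. Both claims now follow from independence and the identity $\alpha\alpha'-1=(\alpha-1)+(\alpha'-1)+(\alpha-1)(\alpha'-1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ac}]
For signs $s,s'$, put
\[
\rho_k(s,s'):=
\begin{cases}
\alpha_s(u_k)\,\alpha_s(v_k),&s\ne s',\\
\alpha_s(f_k)\,\alpha_{-s}(g_k),&s=s'.
\end{cases}
\]
Here $\alpha_{\pm1}$ is taken with parameter $t_k$ for $u_k$ and $v_k$, and with the Poisson means of Lemma~\ref{lem:indep} for $f_k$, $g_k$ and $H$. By that lemma, $\rho_k(s,s')$ is the density under $\PP^\ell$ of the modified cell $k$ when $(J_k,J_{k+1})=(s,s')$, restricted to nonnegative counts. In particular, $r_k:=\rho_k-1$ satisfies $\EE^\ell[r_k(s,s')]\le0$. All the $\rho_k$ have finite moments.

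Let $\bar r_k$ be the average of $r_k(s,s')$ over the four choices of signs. When $\mu_k\ge1$, Lemma~\ref{lem:poisson} and \eqref{eq:dom} give
\begin{equation}\label{eq:r}
\max_{s,s'}\|r_k(s,s')\|_2^2\le C\mu_k^{-1},\qquad \|\bar r_k\|_2^2\le C\mu_k^{-2}.
\end{equation}

Let $\EE_J$ denote expectation over the signs, and define
\[
\rho^{(K)}:=\EE_J\Bigl[\alpha_{-J_0}(H)\prod_{k<K}\rho_k(J_k,J_{k+1})\Bigr].
\]
If $A$ depends only on $H$ and the cells $k<K$, then
\begin{equation}\label{eq:cs}
\mathbb Q^\ell(A)\le\EE^\ell\bigl[\rho^{(K)}\one_A\bigr]\le\|\rho^{(K)}\|_2\,\PP^\ell(A)^{1/2}.
\end{equation}
We claim that $\sup_K\|\rho^{(K)}\|_2<\infty$. Let $J'$ be an independent copy of $J$, and put
\[
\kappa_k:=\EE^\ell\bigl[\rho_k(J_k,J_{k+1})\,\rho_k(J'_k,J'_{k+1})\bigr],\qquad
\eta_k:=\EE^\ell\bigl[r_k(J_k,J_{k+1})\,r_k(J'_k,J'_{k+1})\bigr].
\]
These are functions of the signs, and $0\le\kappa_k\le1+\eta_k$. When $\mu_k\ge1$, \eqref{eq:r} gives $|\eta_k|\le C\mu_k^{-1}$ and $\EE_{J,J'}[\eta_k]=\|\bar r_k\|_2^2\le C\mu_k^{-2}$. Therefore
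\begin{equation}\label{eq:kappa}
\EE_{J,J'}[\kappa_k^2]\le1+2\,\EE_{J,J'}[\eta_k]+\EE_{J,J'}[\eta_k^2]\le1+C\mu_k^{-2}.
\end{equation}
The variables $\kappa_k$ with $k$ even involve disjoint sets of signs, so they are independent. The same is true of those with $k$ odd. Put $C_\ell:=\max_s\|\alpha_s(H)\|_2^2<\infty$. By the independence of the cells and the Cauchy--Schwarz inequality,
\[
\|\rho^{(K)}\|_2^2\le C_\ell\,\EE_{J,J'}\Bigl[\prod_{k<K}\kappa_k\Bigr]
\le C_\ell\prod_{k<K}\EE_{J,J'}[\kappa_k^2]^{1/2}.
\]
Only finitely many $k$ have $\mu_k<1$, and their factors are finite. By \eqref{eq:kappa} and Lemma~\ref{lem:many}, the right-hand side is bounded in $K$. This proves the claim.

Thus \eqref{eq:cs} gives $\mathbb Q^\ell(A)\le C'_\ell\,\PP^\ell(A)^{1/2}$ for all cylinder events $A$, with a finite constant $C'_\ell$. By the monotone class theorem, this inequality extends to all measurable $A$. This proves the proposition, and completes the proof of Theorem~\ref{thm:counter}.
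\end{proof}

\end{document}
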